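\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\title[Non-finitely generated automorphism groups]{Enriques surfaces having a blow-up with non-finitely generated automorphism group}
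\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an Enriques surface in odd characteristic has a blow-up with non-finitely generated automorphism group exactly when it has positive entropy and is not defined over a finite field. Over $\C$, the surfaces having such a blow-up are dense, in the classical topology, in every non-constant algebraic family of Enriques surfaces of positive entropy. In both cases two blowings up are enough.
\end{abstract}

\maketitle

\section{Introduction}

Our base field $k$ is algebraically closed of characteristic $p\neq 2$, where $p=0$ is allowed. An Enriques surface $S$ is the quotient of a K3 surface by an involution without fixed points. It has \emph{positive entropy} if some automorphism acts on the numerical lattice $\Num(S)$ with spectral radius greater than $1$. It is \emph{defined over} a subfield $k_0$ if $S\simeq S_0\otimes_{k_0}k$ for a surface $S_0$ over $k_0$. By a \emph{double blow-up} of $S$ we mean a surface obtained by blowing up a point of $S$ and then a point of the exceptional curve.

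Keum and Oguiso \cite{KO19} found a complex Enriques surface having a blow-up whose automorphism group is not finitely generated. We ask which Enriques surfaces have this property. In odd characteristic we give the complete answer.

\begin{theorem}\label{thm1}
Let $S$ be an Enriques surface over an algebraically closed field of characteristic $p\ge 3$. The following are equivalent.
\begin{enumerate}
\item $\Aut(Y)$ is not finitely generated for some smooth projective surface $Y$ birational to $S$.
\item $\Aut(Y)$ is not finitely generated for some double blow-up $Y$ of $S$.
\item $S$ has positive entropy and is not defined over $\Fp$.
\end{enumerate}
\end{theorem}

Over $\C$ we prove that the property occurs densely in every non-constant family of positive entropy, even a one-dimensional one.

\begin{theorem}\label{thm2}
Let $\mathcal S\to B$ be a smooth projective family of Enriques surfaces over an irreducible complex variety. Assume that the fibers $S_b$ are not all isomorphic and that the very general fiber has positive entropy. Then the set of $b\in B(\C)$ such that $S_b$ has a double blow-up with non-finitely generated automorphism group is dense in the classical topology. If the family is defined over $\Qb$, then the points of this set in $B(\Qb)$ are already dense.

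In particular, such surfaces are dense, in the classical topology, in the ten-dimensional moduli space of complex Enriques surfaces.
\end{theorem}

\begin{remark}\label{rem1}
\begin{enumerate}
\item A smooth projective surface $Y$ birational to $S$ has $S$ as its unique minimal model. So $\Aut(Y)$ is a subgroup of the finitely generated group $\Aut(S)$, and it is discrete.
\item If $S$ has zero entropy, then $\Aut(S)$ is virtually abelian \cite[Proposition 2.8]{MMV24}, so all its subgroups are finitely generated. By the classification in \cite{MMV24}, these are the surfaces with finite automorphism group and the members of the two-dimensional family of Barth and Peters. All other Enriques surfaces, including all those without smooth rational curves, have positive entropy.
\end{enumerate}
\end{remark}

The first variety with discrete, non-finitely generated automorphism group is due to Lesieutre \cite{Le18}, and the first surface to Dinh and Oguiso \cite{DO19}. A rational surface was found recently \cite{DOYZ26}. The example of \cite{KO19} is obtained by four blowings up of a surface in Mukai's two-dimensional family, whose K3 covers are Kummer surfaces of product type. Wang \cite{Wa21} carried it over to characteristic $p>3$. Following Oguiso \cite{Og19}, he also proved finite generation when both the surface and the centers are defined over $\Fp$. Dinh, Gachet, Lin, Oguiso, Wang and Yu \cite{DGLOWY} gave a special complex Enriques surface for which one blowing up suffices.

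Our construction needs no special configuration of curves. We take two elliptic fibrations, and on each of them a translation fixing a smooth fiber pointwise. We then blow up a point where the two fibers meet. Such points appear in the study of finite orbits by Cantat and Dujardin \cite{CD24} and by Corvaja, Tsimerman and Zannier \cite{CTZ23}. To each of them we attach a number $\mu$, its multiplier. For suitable values of $\mu$ we obtain a non-finitely generated abelian quotient, by a variant for higher jets of the idea of \cite{Le18} and \cite{DO19} (Proposition \ref{prop31}). The main step is Theorem \ref{thm32}: if all multipliers are constant, then so is the surface. This is an analogue of McMullen's theorem on rational maps \cite{Mc87}, although the proof is different.

We often use the fact that a subgroup of finite index in a group $G$ is finitely generated exactly when $G$ is. We write $\Dec(S,x)$ for the stabilizer of a point $x$ in $\Aut(S)$. When $p=0$, every positive integer counts as prime to $p$.

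We do not know whether the very general complex Enriques surface has a blow-up with non-finitely generated automorphism group. We also do not decide when one blowing up is enough, and we do not treat characteristic $2$.

\section{Preliminaries}\label{sect2}

In this section we select suitable elliptic fibrations, study the fibers fixed by their translations, and define the multiplier.

\subsection{Automorphisms and elliptic fibrations}

We use the following known facts on an Enriques surface $S$.

\begin{enumerate}
\item[(F1)] $H^0(S,T_S)=0$, so $\Aut(S)$ does not change when $k$ is enlarged. This group is finitely generated, acts on $\Num(S)$ with finite kernel, and has a rational polyhedral fundamental domain on the effective nef cone \cite{Do84}, \cite{Na85}, \cite{Wa21}.
\item[(F2)] $\Aut(S)$ acts on $H^0(S,2K_S)$ through a finite group. See \cite[Theorem 14.10]{Ue75} for $p=0$, \cite[Section 3]{Wa21} for K3 covers of finite height, and \cite{Ny80} for supersingular ones.
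\item[(F3)] Every genus one fibration $f:S\to\P^1$ is elliptic. The class of a fiber is $2e$ with $e$ primitive in the unimodular lattice $\Num(S)$. There are exactly two multiple fibers, of types $2I_n$ with $n\ge0$. The Jacobian fibration $J\to\P^1$ is a rational elliptic surface, hence the blow-up of $\P^2$ at nine possibly infinitely near points, fibered by $|-K_J|$. The fibers $F_t=f^{-1}(t)$ and $J_t$ have the same Kodaira type up to multiplicity \cite[Chapter V]{CD89}. The reducible fibers define a root system $\Psi(f)$ in $e^\perp/\Z e\simeq E_8$. The Mordell--Weil group $\MW(f)$ of $J$ has rank $8-{\rm rank}\,\Psi(f)$, and it acts faithfully on $S$ by translations.
\item[(F4)] If $\MW(f)$ is finite for all $f$, then $\Aut(S)$ is finite \cite{Ko86}, \cite{Ma19}.
\end{enumerate}

We call $f$ \emph{admissible} if $\MW(f)$ is infinite and, in case $p=3$, there is no fiber of type $I_3^*$, $IV^*$ or $III^*$. Then there is no fiber of type $II^*$, so the multiplicities of all fiber components are prime to $p$.

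\begin{lemma}\label{lem21}
If $S$ has positive entropy, then it has at least two admissible fibrations.
\end{lemma}

\begin{proof}
An automorphism of positive entropy preserves no fibration, so it suffices to find one. By (F4) some $f_0$ has ${\rm rank}\,\Psi(f_0)\le7$. This finishes the proof unless $p=3$ and $\Psi(f_0)$ has a component of type $D_7$, $E_6$ or $E_7$.

In that case we use Nikulin's root invariant. See \cite[Sections 3--5]{BG24} for the following description when $p\ne2$. Let $\pi:X\to S$ be the K3 cover. The anti-invariant part of $\NS(X)$ is negative definite and has no vector of square $-2$. Let $R$ be the set of its vectors $v$ with $v^2=-4$ such that $(\pi^*r+v)/2\in\NS(X)$ for some $r\in\Num(S)$ with $r^2=-2$. After halving the form, $R$ is an $ADE$ root system. The assignment $v\mapsto r$ defines a linear map
$$\xi:\Z R\to V:=\Num(S)/2\Num(S)$$
which preserves the quadratic forms $x^2/2 \bmod 2$ and is injective on $R/\pm1$. For isotropic $e\in V\setminus\{0\}$ put $R_e=\{v\in R\mid \xi(v)\cdot e=0\}$. The non-isotropic vectors of $e^\perp/\langle e\rangle\simeq E_8/2E_8$ correspond to the pairs of opposite roots of $E_8$, so the image of $R_e$ defines a root system $\Psi_e\subset E_8$. Up to isomorphism, the systems $\Psi(f)$ are exactly the systems $\Psi_e$.

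Two roots of $R_e$ with the same image have the same products modulo $2$ with all of $R_e$. Hence an irreducible component of $R_e$ maps isomorphically onto a component of $\Psi_e$, except that a component $D_m=\{\pm\epsilon_i\pm\epsilon_j\}$, $m\ge3$, may map onto one of type $A$. For $m\ge5$ the image is then $A_{m-1}$.

Write $\Psi(f_0)=\Psi_{e_0}$. Then $R_{e_0}$ has a component $R_0$ of type $D_7$, $E_6$ or $E_7$. Write $R=R_1\oplus R'$ with $R_1\supset R_0$ irreducible. The roots in the kernel of a homomorphism to $\Z/2$ form $E_8$, $D_8$ or $E_7+A_1$ in $E_8$, and $D_a+D_{n-a}$ or $A_{n-1}$ in $D_n$. Since $\Psi_{e_0}$ has rank at most $7$, the type of $R_1$ is $D_7$, $D_8$, $E_6$ or $E_7$.

Take $D_m\subset R_1$ with $m=7,8,5,6$ respectively, and put
$$e=\xi(2\epsilon_1)=\xi(\epsilon_1+\epsilon_2)+\xi(\epsilon_1-\epsilon_2).$$
This vector is non-zero and isotropic. The contribution of $R_1$ to $\Psi_e$ is $A_6$, $A_7$, $A_4$, $A_5+A_1$ respectively. This leaves no room for $D_7$, $E_6$ or $E_7$. It remains to see that ${\rm rank}\,\Psi_e\le7$.

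If $R_1=D_7$, this holds because the roots of $E_8$ orthogonal to $A_6$ form $A_1$.

If $R_1=D_8$, the non-zero elements of the radical of $D_8/2D_8$ are $2\epsilon_1$ and $\pm\epsilon_1+\epsilon_2+\dots+\epsilon_8$. The last two have odd product with $e_0$, because $R_0=D_7$. So $\xi$ is injective on $D_8/2D_8$. The orthogonal complement of its image in the ten-dimensional space $V$ is then the radical, which is totally isotropic. Hence $R'=\emptyset$ and $\Psi_e=A_7$.

In the other two cases choose $E_6\subset R_0$. The space $\xi(E_6)^\perp$ is isometric to $A_4/2A_4$, the space of even subsets of $\{1,\dots,5\}$, whose non-isotropic vectors are the pairs. So $R'$ is a subsystem of $A_4$, and we may assume $e_0=\{1,2,3,4\}$. As ${\rm rank}\,\Psi_{e_0}\le7$, the system $R'$ contains no $A_2$ supported in $\{1,2,3,4\}$. In particular it has rank at most $3$, which settles the case $R_1=E_6$.

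If $R_1=E_7$, then $\xi(\Z R_1)$ contains a pair $\rho$, and $R'$ is orthogonal to $\rho$. We claim that $R'$ contains no $A_2$. If $R_0=E_7$, this holds because no root of $R'$ lies in $R_{e_0}$. If $R_0=E_6$, it holds because $5\in\rho$. So $\Psi_e$ is the sum of $A_5$ and copies of $A_1$. The roots of $E_8$ orthogonal to $A_5$ form $A_2+A_1$, so there are at most two copies.
\end{proof}

\begin{lemma}\label{lem22}
Let $U\subset\P^1$ be the open set over which $J$ is smooth. The action of the generic fiber of $J$ on that of $f$ extends to an action $J_U\times_US_U\to S_U$, also along the multiple fibers over $U$.
\end{lemma}

\begin{proof}
The source is smooth over $S_U$, hence is a smooth variety. If the rational map were not a morphism, the projection from its graph would contract a rational curve, by Abhyankar's lemma \cite[VI.1]{Kol96}. This curve would embed in a fiber of $S_U\to U$. But the reductions of these fibers are smooth of genus one.
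\end{proof}

\subsection{Torsion values of sections}

\begin{lemma}\label{lem23}
Let $\sigma$ be a section of positive canonical height of an elliptic surface with zero section $O$ over an algebraically closed field. Then $\sigma(t)$ has finite order prime to $p$ for infinitely many points $t$ of the base curve.
\end{lemma}

\begin{proof}
The intersection number $(n\sigma\cdot O)$ tends to infinity with $n$. Fix $t$, and let $n$ run through the integers prime to $p$. If $n\sigma$ meets $O$ over $t$, then $n$ is a multiple of the order $n_0$ of $\sigma(t)$ in the N\'eron model. Multiplication by $n/n_0$ is an automorphism of the formal group, so the local intersection number equals that of $n_0\sigma$. Thus any finite set of points makes a bounded contribution.
\end{proof}

Let $\sigma\in\MW(f)$ have infinite order. Its height is positive \cite{Sh90}. So the set
$$\Sigma(\sigma):=\{t\in\P^1\mid F_t \text{ is smooth and } n\sigma(t)=0 \text{ for some } n \text{ prime to } p\}$$
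is infinite. We call $t\in\Sigma(\sigma)$ \emph{simple} if $n\sigma$ meets $O$ transversally over $t$. This does not depend on $n$. We call $\sigma$ \emph{transversal} if all but finitely many points of $\Sigma(\sigma)$ are simple.

\begin{lemma}\label{lem24}
If $f$ is admissible, then $\MW(f)$ is generated by transversal sections.
\end{lemma}

\begin{proof}
If $p=0$, every section of infinite order is transversal, by a theorem of Ulmer and Urz\'ua \cite{UU19}. Let $p>0$. We use the relation between tangencies and $p$-descent, which is studied in \cite{UV25}.

Let $E$ be the generic fiber of $J$, over $K=k(t)$. It suffices to find a proper subgroup $M\subset E(K)$ of finite index containing every non-transversal $\sigma$ of infinite order, since the elements of infinite order outside $M$ generate $E(K)$. For such a $\sigma$ and infinitely many $t_0$, the point $\sigma \bmod (t-t_0)^2$ has order prime to $p$, and is therefore divisible by $p$. Note that a $k[\varepsilon]/(\varepsilon^2)$-point in the image of a relative Frobenius morphism $\Fr$ has constant coordinates. Note also that a rational function on a curve is a $p$-th power if its differential has infinitely many zeros.

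Suppose first that $j(E)\notin K^p$. Then $[p]={\rm Ver}\circ\Fr$ with ${\rm Ver}:E^{(p)}\to E$ \'etale. By the above remarks, the Weierstrass coordinates are $p$-th powers on some component of ${\rm Ver}^{-1}(\sigma)$. Hence $\sigma=p\tau$ with $\tau\in E(K^{\rm sep})$. The group $E(K^{\rm sep})$ has no point of order $p$. Indeed, $E$ would otherwise be the Frobenius twist of its quotient by this point, and $j(E)$ would be a $p$-th power. So $\tau$ is unique, hence $K$-rational, and we take $M=pE(K)$.

Suppose next that $j(E)\in K^p$. Then $E\simeq E_1^{(p)}$ for an elliptic curve $E_1$ over $K$. If $E$ is supersingular, this follows from $E\simeq E^{(p^2)}$. If $E$ is ordinary, it is the twist of a curve over $K^p$ by a class in $K^\times/K^{\times d}$ with $p\nmid d$, and this class contains a $p$-th power. Now $[p]$ factors through $\Fr:E_1\to E$. So the coordinates of $\sigma$ are $p$-th powers, that is,
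$$\sigma\in M:=\Fr(E_1(K))\supset pE(K).$$

Assume that $M=E(K)$, and let $r\ge1$ be the rank. Then $\Fr:E_1(K)\to E(K)$ is a bijection which multiplies heights by $p$. Let $J_1$ be the elliptic surface of $E_1$. Let $c_t$ and $c_{1,t}$ be the numbers of components of multiplicity one of $J_t$ and $J_{1,t}$. We compare the formula
$$|{\rm disc}\,\NS(J)|=\det(E(K)/{\rm tors})\cdot|E(K)_{\rm tors}|^{-2}\prod_tc_t$$
of \cite{Sh90} with the one for $J_1$. Since $\NS(J)$ is unimodular, we get
$$r\le\sum_t{\rm ord}_p(c_{1,t}/c_t).$$
Each of the $m$ multiplicative fibers contributes $-1$. An additive fiber has $c_{1,t}\le4$, and the parts of $c_t$ and $c_{1,t}$ prime to $p$ agree. So its contribution is positive only if $p=3$, $c_{1,t}=3$ and $c_t=1$, in which case $J_t$ has type $II$. Thus $p=3$ and $r\le a-m$, where $a$ is the number of fibers of type $II$.

Let $a'$ be the number of the other additive fibers. Let $d_t$ be the order of the discriminant at $t$, and $m_t$ the number of components of $J_t$. Then $\sum d_t=12$ and $\sum(m_t-1)=8-r$. In characteristic $3$ a fiber of type $II$ has $d_t\ge3$. Therefore
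$$3a+2a'+m\le\sum_t(d_t-m_t+1)=4+r\le4+a-m .$$
So $a+a'+m\le2$, which gives $m=0$ and $r\le a\le2$. Some fiber is then reducible, whence $a=a'=r=1$. The reducible fiber is additive with eight components, so it has type $I_3^*$ or $III^*$. This contradicts admissibility.
\end{proof}

\subsection{Crossings and their multipliers}

A \emph{crossing} is a triple $(x,A,A')$ as follows: $A$ and $A'$ are translations of infinite order for two distinct fibrations $f$ and $f'$, and the fibers of $f$ and $f'$ through $x\in S$ are smooth and fixed pointwise by $A$ and $A'$ respectively. Its \emph{multiplier} is
$$\mu=\mu(x,A,A'):=\tr(d_xA\circ d_xA')-2\in k .$$

Let $U\subset\mathbb A^1$ be an open set containing $t=f(x)$, over which $f$ is smooth and has a nowhere vanishing vertical vector field $\theta$. The section defining $A$ vanishes at $t$. Hence
\begin{equation}\label{eq21}
d_xA=\id+c\,\theta_x\otimes d_xf ,
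\end{equation}
where $c\in k$ is the derivative of this section at $t$. The number $c$ does not depend on $x\in F_t$. It is non-zero exactly when the section is transversal to $O$ over $t$. In particular $d_xA$ is unipotent. With the same notation for $f'$, we obtain
\begin{equation}\label{eq22}
\mu=c\,c'\,\delta(x),\qquad\text{where }\ \delta:=\theta(f')\,\theta'(f).
\end{equation}
The function $\delta$ is regular on $f^{-1}(U)\cap f'^{-1}(U')$. It vanishes exactly where the two fibrations are tangent.

\begin{lemma}\label{lem25}
Assume that $S$ has positive entropy, and let $f$ be admissible.
\begin{enumerate}
\item For every admissible $f'\neq f$, the function $\delta$ is not identically zero.
\item For some admissible $f'\ne f$, it vanishes along an irreducible curve on which both $f$ and $f'$ are non-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a general fiber. Since ${\rm rank}\,\Psi(f)\le7$, at most one non-multiple fiber is non-reduced. Let $G$ be this fiber if it exists, and $G=F$ otherwise. All multiplicities are prime to $p$, so the saturation of $f^*\Omega^1_{\P^1}$ in $\Omega^1_S$ is $\mathcal O_S(-L)$ with
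$$L=2F-\sum_t(F_t-F_{t,\rm red})\equiv G_{\rm red}.$$
Similarly $L'\equiv G'_{\rm red}$. Thus $L\cdot F=0<L'\cdot F$, and the two subsheaves are different. This proves (1).

Their wedge product vanishes on a divisor numerically equivalent to $L+L'$. This divisor has a component $C$ on which $f$ is non-constant. If $f'$ is constant on $C$, then $d(f|_C)=0$, which is impossible for $p=0$. This proves (2) for $p=0$.

Let $p>0$. Choose a translation $A'$ of $f'$ of infinite order which fixes a smooth fiber $C$ pointwise, and put $f''=f\circ A'^p$. Then $f''\ne f$ as fibrations, since otherwise $A'^p$ would fix a class of positive square and have finite order. By \eqref{eq21}, $d(A'^p)=\id$ along $C$. So $f$ and $f''$ are tangent along $C$, and both are non-constant there.
\end{proof}

\section{Construction and proof of Theorem \ref{thm1}}\label{sect3}

Let $(x,A,A')$ be a crossing and put $T=T_{S,x}$. Since $\Aut(S)$ is finitely generated, there is a finitely generated subfield $K_1\subset k$ over which $S$, $x$ and all automorphisms are defined. Choose a line $v\subset T$ whose slope, in a $K_1$-basis, is algebraic of degree at least $3$ over $K_1$. Let $Y$ be the double blow-up of $S$ at $x$ and at $v\in\P(T)$.

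\begin{proposition}\label{prop31}
Assume that $p>0$ and $\mu\notin\Fp$, or that $p=0$ and $\mu=1/n$ for an integer $n\ge2$. Then $\Aut(Y)$ is not finitely generated.
\end{proposition}

\begin{proof}
We have $\Aut(Y)=\{g\in\Dec(S,x)\mid d_xg(v)=v\}$. By the choice of $v$, the condition says that $d_xg$ is a scalar $\alpha$. Then $g$ acts on $H^0(S,2K_S)$ by $\alpha^4$. So by (F2) the group
$$N:=\{g\in\Dec(S,x)\mid d_xg=\id\}$$
has finite index in $\Aut(Y)$. We show that $N$ is not finitely generated.

As $\mu\ne0$, there is a basis of $T$ in which
\begin{equation}\label{eq31}
a:=d_xA=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad a':=d_xA'=\begin{pmatrix}1&0\\ \mu&1\end{pmatrix}.
\end{equation}
Let $G=\langle a,a'\rangle$. If $p>0$, then $A^p\in N$, so $N\neq\{\id\}$. If $p=0$, then $G$ contains
$$D:=(a^na'^{-1}a^n)(aa'^{-n}a)^{-1}={\rm diag}(n,1/n).$$
The conjugates of $a$ by the powers of $D$ generate a group isomorphic to $\Z[1/n]$. On the other hand, abelian subgroups of ${\rm GL}(10,\Z)$ are finitely generated, and hence so are those of $\Aut(S)$. Thus $N\ne\{\id\}$ in this case too.

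Let $\mathfrak m$ be the maximal ideal at $x$. Let $r\ge2$ be the least integer such that $N$ acts non-trivially on $\mathcal O_{S,x}/\mathfrak m^{r+1}$. Let $W$ be the vector space of homogeneous polynomial maps $T\to T$ of degree $r$. Taking the term of degree $r$ gives a non-zero homomorphism $N\to(W,+)$, which is equivariant for conjugation by $\Dec(S,x)$. So its image $\Lambda$ is stable under $G$. Suppose that $\Lambda$ is finitely generated.

Let $H\subset{\rm SL}(T)$ be the algebraic subgroup fixing $\Lambda$ pointwise. It is normalized by $G$. We claim that it contains a semisimple element of infinite order. If $p>0$, then $\Lambda$ is finite, so $H$ contains a positive power of $aa'$, and the trace $2+\mu$ of $aa'$ is transcendental. If $p=0$, then $D$ acts diagonalizably on $W$ with eigenvalues powers of $n$. Its eigenvalues on the lattice $\Lambda$ are algebraic units, hence all equal to $1$. So $D\in H$, and the claim follows.

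Therefore $H$ contains a maximal torus. If $H\neq{\rm SL}(T)$, its identity component is a torus or a Borel subgroup, so $G$ preserves a set of one or two lines. This is impossible, as $a^2$ and $a'^2$ have no common eigenvector. Thus every $P\in\Lambda$ is ${\rm SL}(T)$-equivariant. For $w\ne0$, the vector $P(w)$ is fixed by the stabilizer of $w$, so it is a multiple of $w$. By transitivity $P$ is a scalar map. Since $r\ge2$, we get $P=0$, a contradiction. Hence neither $\Lambda$ nor $N$ is finitely generated.
\end{proof}

The next theorem supplies the crossings that we need.

\begin{theorem}\label{thm32}
Let $k_0\subset k$ be an algebraically closed subfield, and let $S$ be an Enriques surface of positive entropy over $k$. If the multipliers of all crossings lie in $k_0$, then $S$ is defined over $k_0$.
\end{theorem}

The surface $S$ is defined over an algebraically closed extension of $k_0$ of finite transcendence degree, and the hypotheses pass to any such model. We may lower this degree one step at a time. So we assume that $k$ has transcendence degree $1$ over $k_0$. In Lemmas \ref{lem33}--\ref{lem35} we keep these hypotheses and fix an admissible fibration $f$ with Jacobian $J$.

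\begin{lemma}\label{lem33}
Let $F_{t_1}$ be a multiple fiber such that $J_{t_1}$ is smooth, and let $\sigma$ be transversal. Then $\sigma(t_1)$ is torsion, or the pair $(J_{t_1},\sigma(t_1))$ is defined over $k_0$.
\end{lemma}

\begin{proof}
Assume the contrary. Then $\sigma(t_1)$ has positive canonical height relative to $k/k_0$, by the Lang--N\'eron theorem \cite[Chapter 6]{La83}.

Let $f'\ne f$ be admissible. By Lemmas \ref{lem24} and \ref{lem25} (1), there are a translation $A'$ of infinite order and a smooth fiber $F'$ fixed pointwise by it, such that $c'\ne0$ and $\delta|_{F'}\not\equiv0$. By \eqref{eq22} there is a finite set $Z\subset\P^1(k)$ with the following property. If $t\notin Z$ and $n\sigma(t)=0$ with $n$ prime to $p$, then for each $x\in F_t\cap F'$ the triple $(x,A_\sigma^n,A')$ is a crossing with non-zero multiplier. Here $A_\sigma$ is the translation by $\sigma$. We also fix a simple point $t_*\in\Sigma(\sigma)$.

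Spread out all these data, together with the action of Lemma \ref{lem22}, over a smooth curve $B$ over $k_0$ with $\overline{k_0(B)}=k$. After shrinking $B$, we may assume that the family of surfaces $S_b$ is smooth and projective, that the sections in $Z\setminus\{t_1\}$ are disjoint from $t_1$, and that $t_*$ stays simple on every fiber. The last condition ensures that $n\sigma_b\ne O$ for all $b$ and all $n$ prime to $p$.

By Lemma \ref{lem23}, there is $b\in B(k_0)$ at which $\sigma(t_1)$ specializes to a point of order $n$ prime to $p$. Near $(t_1(b),b)\in\P^1\times B$, the locus $n\sigma=O$ is a curve through this point. It contains neither $\P^1\times\{b\}$ nor the section $t_1$. One of its branches therefore gives a point $t\in\P^1(k)\setminus Z$ with $n\sigma(t)=0$, and a valuation of $k/k_0$ over $b$ for which $t$ specializes to $t_1(b)$.

Take $x\in F_t\cap F'$ and $A=A_\sigma^n$. Then $\mu=\mu(x,A,A')\neq0$. The point $x$ specializes to a point $x_0$ of the double fiber of $S_b$ over $t_1(b)$. The section $n\sigma_b$ vanishes at $t_1(b)$, so $A$ is the identity on this scheme-theoretic fiber. The Zariski tangent space of a double fiber is the whole tangent plane. Hence $d_{x_0}A=\id$, and $\mu$ specializes to $\tr(d_{x_0}A')-2=0$. So $\mu\notin k_0$, a contradiction.
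\end{proof}

Write $j(t)=j(J_t)$. Let $M_{1,2}$ be the coarse moduli space of elliptic curves with a non-zero point. A section $\sigma$ of infinite order defines a rational map
$$m_\sigma:\P^1\dashrightarrow M_{1,2},\qquad t\mapsto(J_t,\sigma(t)).$$
It is non-constant, because $\sigma$ takes torsion values of arbitrarily large order. Let $C_\sigma$ be the closure of its image.

\begin{lemma}\label{lem34}
Let $\sigma$ be transversal. Then $j(t)\in k_0$ for all but finitely many $t\in\Sigma(\sigma)$, and the curve $C_\sigma\subset M_{1,2}$ is defined over $k_0$.
\end{lemma}

\begin{proof}
Take $f'$ as in Lemma \ref{lem25} (2), and a transversal $\sigma'\in\MW(f')$. The map $(f,f')$ is finite and flat over $U\times U'$, say of degree $d$. Let $\Phi(t,t')$ be the norm of $\delta$. For simple $t\in\Sigma(\sigma)\cap U$, let $c(t)\neq0$ be the constant in \eqref{eq21} for the least positive multiple of $\sigma$ vanishing at $t$. Define $c'(t')$ in the same way. Multiplying \eqref{eq22} over the points of $F_t\cap F'_{t'}$, with multiplicities, we get
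\begin{equation}\label{eq32}
c(t)^d\,c'(t')^d\,\Phi(t,t')\in k_0
\end{equation}
for all such $t$ and $t'$.

The function $\Phi$ is not zero, and it vanishes on a curve dominating both factors. So we can choose simple points $t_1'$, $t_2'$ such that $\Phi(\cdot,t_1')$ and $\Phi(\cdot,t_2')$ are non-zero functions with different zero sets. Then
$$\rho(t):=\frac{c'(t_1')^d\,\Phi(t,t_1')}{c'(t_2')^d\,\Phi(t,t_2')}$$
is a non-constant rational function. By \eqref{eq32}, $\rho(t)\in k_0$ for all but finitely many $t\in\Sigma(\sigma)$.

Let $K\subset k$ be a function field of one variable over $k_0$ over which $J$, $\sigma$ and $\rho$ are defined. Let $h$ be the Weil height on $\P^1(k)$ relative to $K$. It vanishes on $k_0$, and $h(z)=[L:k_0(z)]/[L:K]$ if $L/K$ is finite and $z\in L\setminus k_0$. For the above points $t$, the field $L=K(t)$ has degree at most $\deg\rho$ over $K$. Moreover $h(\rho(t))=0$, so $h(t)$ and $h(j(t))$ are bounded. Hence $[L:k_0(j(t))]$ is bounded independently of $t$, as long as $j(t)\notin k_0$.

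If $j(t)\notin k_0$ and $\sigma(t)$ has order $n$, then $(J_t,\sigma(t))$ embeds the function field of the modular curve $X_1(n)$ in $L$, over $k_0(j(t))$. For $n$ prime to $p$ this curve is irreducible over $k_0$, and its degree over the $j$-line tends to infinity with $n$ \cite{KM85}. So $n$ is bounded, which leaves finitely many $t$. This proves the first assertion.

A torsion point of an elliptic curve over $k_0$ is $k_0$-rational. So the irreducible curve $C_\sigma$ contains infinitely many $k_0$-points, and the second assertion follows.
\end{proof}

\begin{lemma}\label{lem35}
The elliptic surface $J\to\P^1$ and all its sections are defined over $k_0$.
\end{lemma}

\begin{proof}
We first find a smooth fiber $J_{t_0}$ such that $(J_{t_0},\sigma(t_0))$ is defined over $k_0$ for every transversal $\sigma$.

If $j$ is non-constant, take any smooth fiber with $j(t_0)\in k_0$. Either $\sigma(t_0)=0$, or $m_\sigma(t_0)$ lies in $C_\sigma\cap\{j=j(t_0)\}$. This is a finite set defined over $k_0$, so it consists of $k_0$-points.

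If $j$ is constant, its value lies in $k_0$ by Lemma \ref{lem34}. There is then no fiber of type $I_n$ with $n\ge1$. So $J_{t_0}$ is smooth if $F_{t_0}$ is a multiple fiber, and this $t_0$ has the required property by Lemma \ref{lem33}.

Write $J_{t_0}=E_0\otimes k$ with $E_0$ an elliptic curve over $k_0$. By Lemma \ref{lem24}, every section meets this fiber in a $k_0$-point. The group ${\rm Pic}(J)$ is generated by sections and fiber components. So every line bundle on $J$ restricts on $J_{t_0}$ to a line bundle defined over $k_0$.

Now write $J$ as the blow-up of $\P^2$ at nine points. The anticanonical curve $J_{t_0}$ maps isomorphically onto a plane cubic, and each center lies on its proper transform. The embedding of $J_{t_0}$ is given by the restriction of the class of a line. The centers are given by the restrictions of the nine exceptional classes, which have degree one. All these data are defined over $k_0$. Hence so are $J$ and its anticanonical map. The sections are $(-1)$-curves, so they are defined over $k_0$ as well.
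\end{proof}

\begin{proof}[Proof of Theorem \ref{thm32}]
We use the $k_0$-structure of Lemma \ref{lem35}. Let $F_{t_1}$ be a multiple fiber. We claim that $t_1\in\P^1(k_0)$. This is clear if $J_{t_1}$ is singular. Otherwise take a transversal $\sigma$. By Lemma \ref{lem33}, $\sigma(t_1)$ is torsion or $m_\sigma(t_1)$ is a $k_0$-point. In both cases $t_1$ lies in a finite set defined over $k_0$, which proves the claim.

Thus the open set $U$ over which $f$ is smooth is of the form $U_0\otimes k$. The surface $S_U$ is a torsor under $J_U$. By (F3) there is a divisor of degree $2$ on the fibers, so the class of this torsor is killed by $2$. Hence $S_U$ is induced from a torsor under $J[2]$. As $p\ne2$, the map
$$H^1_{\text{\rm \'et}}(U_0,J[2])\to H^1_{\text{\rm \'et}}(U,J[2])$$
is bijective, by the invariance of \'etale cohomology under extension of algebraically closed fields. So $S_U$ is defined over $k_0$. By the uniqueness of the minimal model, so is $S$.
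\end{proof}

For the converse direction of Theorem \ref{thm1}, we extend the finiteness results of \cite{Og19} and \cite{Wa21} to centers which need not be defined over $\Fp$.

\begin{proposition}\label{prop36}
Let $S=S_0\otimes k$, where $S_0$ is an Enriques surface over $\Fp$. Then $\Aut(Y)$ is finitely generated for every smooth projective surface $Y$ over $k$ birational to $S$.
\end{proposition}

\begin{proof}
We have $\Aut(S)=\Aut(S_0)$. The surface $Y$ is the blow-up of a finite subscheme $Q\subset S$ whose support is preserved by $\Aut(Y)$. Let $Z$ be the closure of the image of $Q$ in $S_0$. If $Z=S_0$, then some point of $Q$ lies over the generic point of $S_0$. Its stabilizer is trivial, so $\Aut(Y)$ is finite.

Assume that $\dim Z\le1$. Let $C_1,\dots,C_m$ ($m\ge0$) be the one-dimensional components of $Z$. Let $\Gamma\subset\Aut(S_0)$ be the subgroup fixing each of their numerical classes. Since $\Aut(Y)$ preserves $Z$, the group $\Aut(Y)\cap\Gamma$ has finite index in $\Aut(Y)$.

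It also has finite index in $\Gamma$. To see this, let $Z'$ be an infinitesimal neighborhood of $Z$ with $Q\subset Z'\otimes k$. By (F1), the surface $S_0$, an ample class, $Z'$ and all automorphisms are defined over one finite field. For $g\in\Gamma$, the graph of $g|_{Z'}:Z'\to S_0$ has a Hilbert polynomial independent of $g$. So there are only finitely many such restrictions. Hence a subgroup of finite index of $\Gamma$ is the identity on $Z'$, and this subgroup lifts to $Y$.

It remains to show that $\Gamma$ is finitely generated. If the span of the $C_i$ is not negative definite, then $\Gamma$ fixes a non-zero integral class of non-negative square. The stabilizer of such a class in ${\rm O}(\Num(S))$ is finite or virtually $\Z^8$, and we are done.

Otherwise, let $H$ be ample. There are rational numbers $a_i>0$ such that $H'=H+\sum a_iC_i$ is orthogonal to all $C_i$. The class $H'$ is nef and big, and it is positive on all other curves. Let $\Pi$ be the face of the effective nef cone orthogonal to the $C_i$. Since $H'\in\Pi$, the stabilizer of $\Pi$ permutes the $C_i$ and acts on $\Pi$ with finite kernel. In particular it contains $\Gamma$ with finite index. The existence of a rational polyhedral fundamental domain passes from a cone to each face with its stabilizer \cite[Section 3]{GLSW}, and it implies that the acting linear group is finitely presented \cite[Corollary 4.15]{Lo14}. So $\Gamma$ is finitely generated by (F1).
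\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Theorem \ref{thm32} with $k_0=\Fp$ and Proposition \ref{prop31} show that (3) implies (2). Clearly (2) implies (1). Finally, (1) implies (3) by Remark \ref{rem1} and Proposition \ref{prop36}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sect4}

Let $\Omega\subset B(\C)$ be a non-empty classical open set. By Proposition \ref{prop31}, it suffices to find $b\in\Omega$ and a crossing on $S_b$ with multiplier $1/n$, $n\ge2$. We first produce one tangency of fixed fibers which does not persist in the family. We then use Betti coordinates to find such a tangency over $\Omega$.

\subsection{A tangency which does not persist}

The geometric generic fiber has positive entropy, because it is isomorphic as a scheme to the very general fiber. It is not defined over $\C$. Otherwise the period map would be constant on a dense open set, hence constant, and all fibers would be isomorphic by the Torelli theorem \cite{Na85}. So by Theorem \ref{thm32} it has a crossing $(x,A,A')$ with $\mu\notin\C$.

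We replace $B$ by a finite \'etale cover of a Zariski open subset, and $\Omega$ by its preimage, so that this crossing extends to a crossing on every fiber. Then $\mu$ is a non-constant regular function on $B$. We next restrict to a curve meeting $\Omega$ on which $\mu$ is non-constant. So we may assume that $B$ is a smooth connected curve.

The function $\mu$ omits only finitely many values. Choose $b_1\in B$ and an integer $l\ge1$ with $\mu(b_1)=-1/l$. Let $F$ and $F'$ be the two fixed fibers through $x$, and put $g=A^lA'$. In the basis \eqref{eq31}, their tangent lines are spanned by $(1,0)$ and $(0,1)$, and
$$d_xg\,(1,0)=(1+l\mu,\ \mu).$$
We replace $f$, $A$, $F$ by $f\circ g^{-1}$, $gAg^{-1}$, $g(F)$. Then the following holds.

\begin{enumerate}
\item[$(*)$] The fibers $F_b$ and $F'_b$ are tangent at $x(b)$ for $b=b_1$, and transversal at $x(b)$ for all other $b$ near $b_1$. The differentials of $A$ and $A'$ at $x(b_1)$ are not the identity.
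\end{enumerate}

The two fibrations are distinct on every $S_b$, as $F\cdot F'>0$. Let $\mathcal U\subset\mathcal S$ be the Zariski open set of points lying on smooth fibers of both. Let $\mathcal T\subset\mathcal U$ be the surface along which the two fibrations of $S_b$ are tangent.

\subsection{Betti coordinates}

Let $\sigma$ be the section defining $A$. Locally on the open subset of $\P^1\times B$ over which $f$ is smooth, choose periods $\omega_1,\omega_2$ and an elliptic logarithm $z$ of $\sigma$. Write
$$z=\beta_1\omega_1+\beta_2\omega_2,\qquad\beta=(\beta_1,\beta_2)\in\R^2 .$$
The map $\beta$ is real analytic, each of its level sets is the zero set of a holomorphic function, and $\beta\in\Q^2$ exactly where $\sigma$ is torsion. The form
$$\eta:=dz-\beta_1d\omega_1-\beta_2d\omega_2=\omega_1d\beta_1+\omega_2d\beta_2$$
is real analytic of type $(1,0)$, and has the same kernel as $d\beta$. Up to a nowhere vanishing factor, it is independent of the choices. At a point where $N\beta\in\Z^2$, the constant $c$ of \eqref{eq21} for $A^N$ is a non-zero multiple of $\eta(\partial_t)$. We define $\sigma'$, $z'$, $\beta'$, $\eta'$ in the same way for $A'$, and we pull everything back to $\mathcal U$.

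\begin{lemma}\label{lem41}
There is an irreducible component $\mathcal T_0$ of $\mathcal T$, dominating $B$, such that
$$(\eta\wedge\eta')|_{\mathcal T_0}\ne0,\qquad\eta(\partial_t)\ne0,\qquad\eta'(\partial_{t'})\ne0$$
on a dense open subset, in the classical topology, of the smooth locus of $\mathcal T_0$.
\end{lemma}

\begin{proof}
Let $F_b$ and $F_b'$ lie over $t(b)$ and $t'(b)$. Choose coordinates $(s,u,b)$ on $\mathcal S$ near $x(b_1)$ with $s=f-t(b)$ and $x(b)=(0,0,b)$. Let $\psi(u,b)$ be the restriction of $f'-t'(b)$ to $\{s=0\}$. Then $\mathcal T\cap\{s=0\}$ is given by $\partial_u\psi=0$.

By $(*)$, $\psi(\cdot,b_1)$ has a zero of finite order $m\ge2$ at $u=0$. For $b\ne b_1$ close to $b_1$, the function $\psi(\cdot,b)$ has $m$ zeros near $0$ and its derivative has $m-1$, counted with multiplicity. The zero $u=0$ is simple, so there are at least two distinct zeros. They account for at most $m-2$ zeros of the derivative. Hence $\mathcal T\cap\{s=0\}$ has a branch $\Delta$ through $x(b_1)$ on which $b$ is non-constant and $\psi\not\equiv0$. Let $\mathcal T_0$ be a component of $\mathcal T$ containing $\Delta$.

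Choose the logarithms $z$ and $z'$ so that they vanish at $x(b_1)$. By $(*)$, they are unit multiples of $s$ and of $f'-t'(b)$ near this point. Hence $\eta(\partial_t)$ and $\eta'(\partial_{t'})$ do not vanish there. Moreover $\beta'$ is non-constant on $\Delta$, so $\eta'|_\Delta\not\equiv0$. Since $\beta=O(|s|)$, we also have
$$\eta=\bigl(c(b)+O(|s|)\bigr)\,ds+O(|s|)\,db,\qquad c(b)\neq0 .$$

Over a general point of $\Delta$, the normalization of $\mathcal T_0$ is smooth and has local coordinates $(w,b)$ with $s=w^e$ for some $e\ge1$. Write $\eta'=P\,dw+Q\,db$ there. We may choose the point so that $Q\ne0$ at it. Then
$$\eta\wedge\eta'=\bigl(e\,c(b)\,Q\,w^{e-1}+O(|w|^e)\bigr)\,dw\wedge db,$$
which is non-zero for small $w\ne0$. Thus the three conditions hold at some smooth point of $\mathcal T_0$. Each of them fails on a real analytic subset, and the smooth locus of $\mathcal T_0$ is connected. The lemma follows.
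\end{proof}

Since $\mathcal T_0$ dominates $B$, there is a non-empty open subset of $\mathcal T_0$ over $\Omega$ on which the conditions of Lemma \ref{lem41} hold and $\mathcal T$ is smooth. There $(\beta,\beta'):\mathcal T_0\to\R^4$ is a local diffeomorphism. So it takes a value in $\Q^4$ at some point $y_0$ of this subset. Let $N$ be a common denominator.

Near $y_0$, the equations $\beta=\beta(y_0)$ and $\beta'=\beta'(y_0)$ define the zero set of two holomorphic functions on the threefold $\mathcal U$. Let $Z$ be an irreducible germ of a curve through $y_0$ in this set. By the choice of $y_0$, we have $Z\cap\mathcal T=\{y_0\}$. For each $y\in Z$, the triple $(y,A^N,A'^N)$ is a crossing on the surface $S_b$ containing $y$, and its constants $c$ and $c'$ are non-zero. By \eqref{eq22}, the holomorphic function
$$y\mapsto\mu(y,A^N,A'^N)$$
on $Z$ vanishes at $y_0$ and nowhere else. By the open mapping theorem, for every large $n$ it takes the value $1/n$ at a point $y$ lying over $\Omega$. This proves the first assertion of Theorem \ref{thm2}.

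If the family is defined over $\Qb$, we apply Theorem \ref{thm32} with $k_0=\Qb$, and we choose the cover and the curve over $\Qb$. The point $y$ is then an isolated solution of the equations $N\sigma=O$, $N\sigma'=O$ and $\mu(y,A^N,A'^N)=1/n$, which are defined over $\Qb$. So $y$ is a $\Qb$-point.

The last assertion follows by taking a family which dominates the moduli space, such as the family of Enriques sextics. This completes the proof of Theorem \ref{thm2}. \qed

\begin{thebibliography}{DGLOWY}

\bibitem[BG24]{BG24} Brandhorst, S., Gonz\'alez-Alonso, V.: \textit{527 elliptic fibrations on Enriques surfaces}, arXiv:2408.00306.

\bibitem[CD24]{CD24} Cantat, S., Dujardin, R.: \textit{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. {\bf 160} (2024).

\bibitem[CTZ23]{CTZ23} Corvaja, P., Tsimerman, J., Zannier, U.: \textit{Finite orbits in surfaces with a double elliptic fibration and torsion values of sections}, arXiv:2302.00859.

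\bibitem[CD89]{CD89} Cossec, F., Dolgachev, I.: \textit{Enriques surfaces I}, Progress in Mathematics {\bf 76}, Birkh\"auser, 1989.

\bibitem[DGLOWY]{DGLOWY} Dinh, T.-C., Gachet, C., Lin, H.-Y., Oguiso, K., Wang, L., Yu, X.: \textit{Smooth projective surfaces with infinitely many real forms}, arXiv:2210.04760.

\bibitem[DO19]{DO19} Dinh, T.-C., Oguiso, K.: \textit{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. {\bf 168} (2019) 941--966.

\bibitem[DOYZ26]{DOYZ26} Dinh, T.-C., Oguiso, K., Yu, X., Zhou, Q.: \textit{A rational surface with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.

\bibitem[Do84]{Do84} Dolgachev, I.: \textit{On automorphisms of Enriques surfaces}, Invent. Math. {\bf 76} (1984) 163--177.

\bibitem[GLSW]{GLSW} Gachet, C., Lin, H.-Y., Stenger, I., Wang, L.: \textit{The effective cone conjecture for Calabi--Yau pairs}, arXiv:2406.07307.

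\bibitem[KM85]{KM85} Katz, N., Mazur, B.: \textit{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies {\bf 108}, Princeton University Press, 1985.

\bibitem[KO19]{KO19} Keum, J., Oguiso, K.: \textit{A surface birational to an Enriques surface with non-finitely generated automorphism group}, arXiv:1904.04451.

\bibitem[Kol96]{Kol96} Koll\'ar, J.: \textit{Rational curves on algebraic varieties}, Springer-Verlag, 1996.

\bibitem[Ko86]{Ko86} Kondo, S.: \textit{Enriques surfaces with finite automorphism groups}, Japan. J. Math. {\bf 12} (1986) 191--282.

\bibitem[La83]{La83} Lang, S.: \textit{Fundamentals of Diophantine geometry}, Springer-Verlag, 1983.

\bibitem[Le18]{Le18} Lesieutre, J.: \textit{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. {\bf 212} (2018) 189--211.

\bibitem[Lo14]{Lo14} Looijenga, E.: \textit{Discrete automorphism groups of convex cones of finite type}, Compos. Math. {\bf 150} (2014) 1939--1962.

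\bibitem[Ma19]{Ma19} Martin, G.: \textit{Enriques surfaces with finite automorphism group in positive characteristic}, arXiv:1703.08419.

\bibitem[MMV24]{MMV24} Martin, G., Mezzedimi, G., Veniani, D. C.: \textit{Enriques surfaces of zero entropy}, arXiv:2406.18407.

\bibitem[Mc87]{Mc87} McMullen, C.: \textit{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. {\bf 125} (1987) 467--493.

\bibitem[Na85]{Na85} Namikawa, Y.: \textit{Periods of Enriques surfaces}, Math. Ann. {\bf 270} (1985) 201--222.

\bibitem[Ny80]{Ny80} Nygaard, N.: \textit{Higher de Rham--Witt complexes of supersingular K3 surfaces}, Compositio Math. {\bf 42} (1980/81) 245--271.

\bibitem[Og19]{Og19} Oguiso, K.: \textit{A surface in odd characteristic with discrete and non-finitely generated automorphism group}, arXiv:1901.01351.

\bibitem[Sh90]{Sh90} Shioda, T.: \textit{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Paul. {\bf 39} (1990) 211--240.

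\bibitem[Ue75]{Ue75} Ueno, K.: \textit{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Mathematics {\bf 439}, Springer-Verlag, 1975.

\bibitem[UU19]{UU19} Ulmer, D., Urz\'ua, G.: \textit{Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geography of surfaces}, arXiv:1908.02208.

\bibitem[UV25]{UV25} Ulmer, D., Voloch, J. F.: \textit{New unlikely intersections on elliptic surfaces}, arXiv:2508.06680.

\bibitem[Wa21]{Wa21} Wang, L.: \textit{On automorphisms and the cone conjecture for Enriques surfaces in odd characteristic}, arXiv:1908.07928.

\end{thebibliography}
\end{document}
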